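# Every Maxwell–Dirac solitary wave with frequency in (−m, 0) is unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solitary wave of the three-dimensional Maxwell–Dirac system with frequency in $(-m,0)$ has infinitely many exponentially growing modes and is orbitally unstable. No smallness, symmetry or genericity is assumed. In particular, the small amplitude waves, which were expected to be stable, are unstable.

## 1. Introduction

With mass and charge scaled to $1$, the Maxwell–Dirac system on $\mathbb R^3$ in Coulomb gauge is
$$i\partial_t\psi=(D+A^0-\alpha\cdot A)\psi,\quad -\Delta A^0=|\psi|^2,\quad(\partial_t^2-\Delta)A=\mathbb P(\psi^*\alpha\psi),\quad\operatorname{div}A=0.\tag{1}$$
Here $D=-i\alpha\cdot\nabla+\beta$ in the standard representation, and $\mathbb P$ projects onto divergence-free fields. A *solitary wave* is a solution
$$\psi=e^{-i\omega t}\phi(x),\quad 0\ne\phi\in H^{1/2},\qquad A^0=(-\Delta)^{-1}|\phi|^2,\quad A=(-\Delta)^{-1}(\phi^*\alpha\phi).$$
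Its current is divergence-free, so it also satisfies the Lorenz gauge condition.

**Known results.** Solitary waves were found numerically by Wakano [18] and Lisi [15]. Esteban, Georgiev and Séré [11] proved existence for every $\omega\in(-1,0)$, and Abenda [1] extended the range to $(-1,1)$. Comech and Stuart [8] constructed a branch bifurcating from the Choquard ground state at $\omega=-1$. Nolasco [16] constructed a normalized wave, with $\omega\in(-1,0)$ in our convention.

To our knowledge, none of these waves has been proved stable or unstable. The closest results concern other models.

- Boussaïd and Comech [4] proved spectral stability of small waves in a class of Soler models.
- Comech and Zubkov [9] argued for spectral stability of small waves of the Dirac–Coulomb system, which omits $A$. Chen, Guo and Zeng [7] proved uniqueness and nondegeneracy of its ground states near the nonrelativistic limit.
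- The Choquard ground state is stable. This led Comech and Stuart [8] to expect spectral stability of their branch.

Boussaïd, Comech and Kulkarni [5] ask whether (1) has stable localized solutions, and note that the evidence suggests stability near $\omega=-1$.

**The new result.** Let $\mathcal Z^k=H^k\times H^k\times H^{k-1}$, for integers $k\ge2$, be the space of data $(\psi,A,\partial_tA)$ with real divergence-free fields. Let $\mathcal L$ be the complexified generator of the linearization of (1) at a solitary wave, in the frame rotating with $e^{-i\omega t}$. The *orbit* of the wave is the set of its images under phase rotations, translations and spatial rotations.

**Theorem.** *Consider any solitary wave of (1) with $-1<\omega<0$.*

*(a) The operator $\mathcal L$ has infinitely many eigenvalues $\Lambda_j$ with $\operatorname{Re}\Lambda_j>0$ and $\Lambda_j\to i(1+\omega)$. The eigenfunctions belong to every Sobolev space $H^k$.*

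*(b) For every $k\geq2$ there is $\epsilon_0>0$ with the following property. There are data arbitrarily close to the wave in $\mathcal Z^k$ whose solutions later reach $L^2$-distance at least $\epsilon_0$ from its orbit.*

This settles the stability problem for all the waves in [8], [11] and [16], and for any excited states in the same frequency range. We do not treat $0\le\omega<1$, and we give no lower bound on the growth rates.

**Method.** We start from the key idea of [4]. One continues the free resolvent analytically between exponentially weighted spaces and takes a Schur complement. Eigenvalues near an embedded threshold then become characteristic roots of a holomorphic operator function, which can be counted by the argument principle.

In [4] the count is finite and a symmetry accounts for every root. Here the Coulomb tail of the wave creates infinitely many hydrogen-like modes of negative energy inside the electromagnetic continuum, and the count forces roots off the axis.

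That radiation can destabilize modes of negative energy is classical [10, 12, 13]. For solitary waves, the nonvanishing of the coupling is usually assumed. We prove that the coupling at the threshold has infinite rank (§5), using complex exponential waves as in inverse scattering at fixed energy [17]. We then prove that it would have finite rank if (a) failed (§6).

**Notation.** We write $r=|x|$, and $L^2_s$, $H^k_s$ for spaces with weight $\langle x\rangle^s$. Inner products are linear in the second argument. The disc $|\lambda|<\rho$ is $\mathbb D_\rho$, and its open upper half is $\mathbb D^+_\rho$. For a holomorphic family, $F^\#(\lambda)=F(\bar\lambda)^*$.

## 2. The solitary wave at infinity

Put $V=A^0-\alpha\cdot A$ and $H=D+V$, so that $H\phi=\omega\phi$. Set
$$\kappa=\sqrt{1-\omega^2},\qquad\nu_0=1+\omega,\qquad Z=\frac{\|\phi\|^2}{4\pi},\qquad\gamma=\frac{|\omega|Z}{\kappa}-1>-1.$$
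Since $\omega<0$, we have $\nu_0<\kappa$.

Kato's inequality shows that $V$ is bounded, so $\phi\in H^1$. By Hardy's inequality, $\phi\in H^k$ implies $V\in W^{k,\infty}$, and hence $\phi\in H^{k+1}$. Since $V\to0$ at infinity, $\sigma_{\rm ess}(H)=\mathbb R\setminus(-1,1)$. By the Combes–Thomas argument, $\phi$ and its derivatives decay exponentially.

Call a function *short-range* if its derivatives of order $j$ are $O(r^{-2-j})$ at infinity, for all $j\ge0$. A *short-range operator* is a first-order matrix differential operator with such coefficients. We have $\int\phi^*\alpha\phi=i\langle\phi,[H,x]\phi\rangle=0$, so the multipole expansion shows that $A$ and $A^0-Z/r$ are short-range. With $M_E=D+E-A^0-\alpha\cdot A$, it follows that
$$M_E(H-E)=-\Delta+1-E^2+2EZ/r+W\tag{2}$$
for a short-range operator $W$ depending on $E$.

**Lemma 1 (Carleman estimate).** *Let $P=-\Delta+k^2-\zeta/r+W$, with $k\ge0$, $\zeta>0$ and $W$ short-range. Let primes denote $r\partial_r$. Let $\varphi$ be radial and put $p=\varphi'^2+\zeta r-k^2r^2$. Suppose that for some $c>0$ and all $r\ge1$,*
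$$\varphi'\ge c,\qquad\varphi''\ge0,\qquad|\varphi''''|\le\varphi',\qquad p'\ge c(r+\varphi').$$
*Then there are $r_0$ and $C$, depending only on $P$ and $c$, such that*
$$\int\varphi'p'\,r^{-2}e^{2\varphi}|f|^2\,dx\le C\int r^2e^{2\varphi}|Pf|^2\,dx,\qquad f\in C_c^\infty(\{r>r_0\}).$$

*Proof.* Put $t=\log r$ and $g=r^{1/2}e^\varphi f$, and use norms on the cylinder $\mathbb R\times S^2$. Then $-r^{5/2}e^\varphi(P-W)f=(\mathsf S+\mathsf A)g$, where
$$\mathsf S=\partial_t^2+\Delta_{S^2}-\tfrac14+p,\qquad\mathsf A=-2\varphi'\partial_t-\varphi''.$$
The first operator is symmetric and the second is antisymmetric. Their commutator is $-4\partial_t\varphi''\partial_t-\varphi''''+2\varphi'p'$. Hence
$$\|(\mathsf S+\mathsf A)g\|^2\ge\|\mathsf Sg\|^2+\int\varphi'(2p'-1)|g|^2.$$
Pairing $\mathsf Sg$ with $r^{-2}g$ gives
$$\|r^{-1}\nabla_{t,\theta}g\|^2\le\|\mathsf Sg\|\|g\|+C\int(1+\varphi'^2r^{-2})|g|^2.$$
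Since $|r^{5/2}e^\varphi Wf|\le C|g|+Cr^{-1}(|\nabla_{t,\theta}g|+\varphi'|g|)$, we get
$$\|r^{5/2}e^\varphi Wf\|^2\le\tfrac14\|\mathsf Sg\|^2+C\int(1+\varphi'^2r^{-2})|g|^2.$$
Finally $1+\varphi'^2r^{-2}\le Cr^{-1}\varphi'p'$, so this error is absorbed when $r_0$ is large. ∎

**Lemma 2.** *We have $|\phi|+|\nabla\phi|\le C\langle x\rangle^\gamma e^{-\kappa r}$. Moreover, $r^{-\gamma}e^{\kappa r}\phi(r\theta)$ converges uniformly on $S^2$ to a function $\Phi\not\equiv0$.*

*Proof.* By (2), $P\phi=0$, where $P$ is as in Lemma 1 with $k=\kappa$ and $\zeta=2\kappa(\gamma+1)$. Let $\Omega$ denote any product of rotation vector fields, possibly empty. Commutators of $W$ with rotation fields are short-range. So $P\Omega\phi$ is a sum of short-range operators applied to shorter products $\Omega'\phi$. Consider the statement
$$(B_a):\qquad|\Omega\phi|+|\nabla\Omega\phi|=O(r^ae^{-\kappa r})\quad\text{for every }\Omega.$$
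By interior elliptic estimates, $(B_a)$ follows from the corresponding bounds for the $L^2$ norms of all $\Omega\phi$ on unit balls.

Fix $b>\gamma+1$ and put $\psi_n=\min(\kappa r-b\log r,n)$. For large $r$ we have $\kappa^2-|\nabla\psi_n|^2-\zeta/r\ge c/r$. For $f$ supported there, expanding $\operatorname{Re}\langle e^{2\psi_n}f,Pf\rangle$ gives
$$\|\nabla(e^{\psi_n}f)\|+\|r^{-1/2}e^{\psi_n}f\|\le C\|r^{1/2}e^{\psi_n}Pf\|.$$
Apply this to cutoffs of $\Omega\phi$, by induction on the length of $\Omega$, and let $n\to\infty$. This proves $(B_a)$ for some $a$, which we choose with $a-\gamma\notin\mathbb Z$.

Assume $(B_a)$. Put $g=r^{-\gamma}e^{\kappa r}\Omega\phi$ and $\varrho=r^{2\gamma+2}e^{-2\kappa r}$. Along each ray the equation reads $\varrho^{-1}\partial_r(\varrho\,\partial_rg)=O(r^{a-\gamma-2})$. Integration from infinity gives
$$\partial_rg=O(r^{a-\gamma-2}).\tag{3}$$
If $a>\gamma+1$, this yields $(B_{a-1})$. Once $a<\gamma+1$, it shows that every $g$ converges uniformly. This proves $(B_\gamma)$ and the existence of $\Phi$.

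Suppose $\Phi\equiv0$. The limits of the other functions $g$ are derivatives of $\Phi$, so they vanish too. Then (3) gives $(B_a)$ for every $a\in\mathbb R$.

We may therefore apply Lemma 1 to a cutoff of $\phi$, with $\varphi=\kappa r+n\log r$. Here $p'=(2\kappa n+\zeta)r$, so the hypotheses hold uniformly in $n\geq0$. Letting $n\to\infty$ shows that $\phi$ vanishes outside a ball. Since $|\Delta\phi|\le C(|\phi|+|\nabla\phi|)$, unique continuation [3] gives $\phi=0$, a contradiction. ∎

## 3. Eigenvalues as characteristic roots

Perturb $\phi$ by $ue^{i\nu t}+\overline{we^{i\nu t}}$ and $A$ by $2\operatorname{Re}(ae^{i\nu t})$. For $U=(u,w)\in L^2(\mathbb R^3,\mathbb C^8)$, put
$$\mathsf nU=\phi^*u+\bar\phi^*w,\qquad\mathsf jU=\phi^*\alpha u+\bar\phi^*\bar\alpha w.$$
Bars on matrices and operators denote complex conjugation.

Let $\nu=\nu_0+\lambda$, with $\lambda$ small and not real. The linearized Maxwell equation gives $a=\mathbb P(-\Delta-\nu^2)^{-1}\mathsf jU$. The linearized Dirac equation then says that $U$ is annihilated by
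$$\begin{pmatrix}-H-1-\lambda&0\\0&1+2\omega+\lambda-\bar H\end{pmatrix}-\mathsf n^*(-\Delta)^{-1}\mathsf n+\mathsf j^*\mathbb P(-\Delta-\nu^2)^{-1}\mathsf j.\tag{4}$$
For $\operatorname{Im}\lambda>0$, call this operator $T_+(\lambda)$. Its domain is $H^1$.

Let $h_\nu=e^{i\nu r}/(4\pi r)$. For $\operatorname{Im}\nu>0$, the kernel of $\mathbb P(-\Delta-\nu^2)^{-1}$ is
$$\mathcal G_\nu=h_\nu I+\nu^{-2}\nabla\nabla^T(h_\nu-h_0).$$
It is holomorphic in $\nu\neq0$, and
$$\frac{\mathcal G_\nu-\mathcal G_{-\nu}}{2i}=\frac{\nu}{16\pi^2}\int_{S^2}(I-\theta\theta^T)e^{i\nu\theta\cdot x}\,d\theta.$$
Define $F(\lambda)$, with values in $\mathcal E=L^2(S^2,\mathbb C^3)$, and $\mathcal K(\lambda)$ by
$$(FU)(\theta)=\frac{\sqrt\nu}{4\pi}(I-\theta\theta^T)\int e^{-i\nu\theta\cdot x}\,\mathsf jU\,dx,$$
$$\mathcal KU=-\mathsf n^*(h_0*\mathsf nU)+\tfrac12\,\mathsf j^*\big((\mathcal G_\nu+\mathcal G_{-\nu})*\mathsf jU\big).$$
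Let $T_0$ be the diagonal matrix in (4) plus $\mathcal K$. The formula
$$T_\pm=T_0\pm iF^\#F$$
continues $T_+$ to a small disc $\mathbb D_\rho$ and defines $T_-$. We have $T_0^\#=T_0$ and $T_+^\#=T_-$.

By Lemma 2, the kernel of $\mathcal K(\lambda)$ and its gradient are bounded by $Ce^{-\kappa'(|x|+|x'|)}(1+|x-x'|^{-2})$, for any $\kappa'<\kappa-|\operatorname{Im}\lambda|$. Hence $\mathcal K:L^2_{-1}\to H^1_1$ is compact and holomorphic, and
$$\|e^{\kappa'\langle x\rangle}\mathcal K(0)U\|_{H^1}\le C_{\kappa'}\|U\|_{L^2_{-1}},\qquad\kappa'<\kappa.\tag{5}$$
Likewise, $F:L^2_{-1}\to\mathcal E$ and $F^\#:\mathcal E\to H^1_1$ are holomorphic in Hilbert–Schmidt norm. Since $|1+2\omega|<1$, the operators $T_0$ and $T_\pm$ are Fredholm of index zero on the slit disc $\mathbb D_\rho\setminus[0,\rho)$.

Suppose $T_+(\lambda)$ is not invertible for some $\lambda\in\mathbb D_\rho^+$. Its adjoint, which is (4) at $\bar\lambda$, then has a null vector $U$. Elliptic regularity puts $U$ and $a$ in every $H^k$. Thus $i(\nu_0+\bar\lambda)$ is an eigenvalue of $\mathcal L$, with real part $\operatorname{Im}\lambda>0$.

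To prove part (a), it therefore suffices to show that **every half-disc $\mathbb D^+_\rho$ contains a point where $T_+$ is not invertible.**

## 4. A periodic limit at the threshold

### 4.1. The hydrogen resolvent

For small $\lambda\le0$, put
$$k=\sqrt{1-(1+\lambda)^2},\qquad\mathsf H_\lambda=-\Delta+k^2-2(1+\lambda)Z/r.$$
For large integers $N$ and $z\in(0,1)$, define $\lambda_N(z)$ by $(1+\lambda)Z=k(N+z)$. Then $k\asymp N^{-1}$, $-\lambda_N\asymp N^{-2}$ and $\partial_z\lambda_N\asymp N^{-3}$.

**Lemma 3.** *Let $s>3/4$. As $N\to\infty$,*
$$\mathsf H_{\lambda_N(z)}^{-1}\longrightarrow\mathsf R(z)=\mathsf R_0-\cot(\pi z)\,\Gamma$$
*in the norm of operators $L^2_s\to H^1_{-s}$, locally uniformly in $z\in(0,1)$. The operators $\mathsf R_0$ and $\Gamma$ are symmetric, and $\Gamma\ge0$. If $f\in L^2_s$ and $\langle f,\Gamma f\rangle=0$, then $\Gamma f=0$ and $\mathsf R(z)f\in H^1_{s-3/2}$.*

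*Proof.* We use the Kustaanheimo–Stiefel transformation [14]. The Hopf map $\varpi:\mathbb R^4\to\mathbb R^3$ satisfies
$$|\varpi(X)|=|X|^2,\qquad\Delta(f\circ\varpi)=4|X|^2(\Delta f)\circ\varpi,\qquad\int f\circ\varpi\,dX=\frac\pi4\int\frac fr\,dx.$$
The map $\iota f=(rf)\circ\varpi$ is bounded from $L^2_s(\mathbb R^3)$ to $L^2_{2s-1}(\mathbb R^4)$ for every real $s$, and
$$\mathsf H_\lambda^{-1}=\tfrac{16}\pi\,\iota^*(\mathcal O-E)^{-1}\iota,\qquad\mathcal O=-\Delta_X+4k^2|X|^2,\qquad E=8k(N+z)\to8Z.$$
This identity is checked on $C_c^\infty(\mathbb R^3\setminus0)$. For such data the solution is bounded, so the origin of $\mathbb R^4$ is a removable singularity.

We restrict $\mathcal O$ to even functions. Its eigenvalues are then $8kj$, $j\ge1$, with projections $P_j$, and $e^{-it\mathcal O}$ has period $T=\pi/(4k)$. Write $\|\cdot\|_{(\sigma)}$ for the norm of operators $L^2_\sigma\to L^2_{-\sigma}$. Mehler's formula bounds the kernel of $e^{-it\mathcal O}$ by $Ct^{-2}$ for $|t|\le T/2$. Hence
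$$\|e^{-it\mathcal O}\|_{(3)}\le C\langle t\rangle^{-2},\qquad|t|\le T/2.\tag{6}$$

*Uniform bound.* Since $P_j=T^{-1}\int_{-T/2}^{T/2}e^{8ikjt}e^{-it\mathcal O}dt$, estimate (6) gives
$$\|P_j-P_N\|_{(3)}\le Ck\,(k|j-N|)^{1/2}.$$
For $|j-N|\le N/2$ and $\sigma>1/2$ we also have $\|P_j\|_{(\sigma)}\le Ck$. This is a rescaled Hermite trace estimate (compare [6]), whose proof we recall.

The $n$th normalized Hermite function is $O(n^{-1/4})$ on $[-\sqrt n,\sqrt n]$. So a normalized eigenfunction of the one-dimensional oscillator with index $n\ge c/k$ has mass at most $CkM$ in $[-M,M]$, for every $M$. Split an element of $\operatorname{Ran}P_j$ into four parts, according to the first coordinate $X_i$ carrying the largest Hermite index. Within each part the terms are orthogonal in the other three variables. Integration against $\langle X_i\rangle^{-2\sigma}$ gives the estimate.

By interpolation, for each $\sigma>1/2$ there is $\vartheta>0$ such that $\|P_j-P_N\|_{(\sigma)}\le Ck(k|j-N|)^\vartheta$ in this range of $j$. Therefore both terms in
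$$\sum_{|j-N|\le N/2}\frac{P_j-P_N}{8k(j-N-z)}+\frac{P_N}{8k}\sum_{|j-N|\le N/2}\frac1{j-N-z}$$
are uniformly bounded in $\|\cdot\|_{(\sigma)}$. The rest of the spectral sum for $(\mathcal O-E)^{-1}$ is uniformly bounded on $L^2$. Thus $\mathsf H^{-1}_{\lambda_N(z)}:L^2_s\to L^2_{-s}$ is uniformly bounded for every $s>3/4$.

*The limit.* With $q=e^{2\pi iz}$, periodicity gives
$$(\mathcal O-E)^{-1}=\frac i{1-q}\Big(\int_0^{T/2}+\,q\int_{-T/2}^0\Big)e^{-it(\mathcal O-E)}\,dt.$$
As $k\to0$, $e^{-it\mathcal O}\to e^{it\Delta}$ strongly. By (6), the right side converges weakly on $L^2_3$ to
$$\frac{R_+-qR_-}{1-q}=\frac{R_++R_-}2-\cot(\pi z)\frac{R_+-R_-}{2i},\qquad R_\pm=(-\Delta_X-8Z\mp i0)^{-1}.$$
This defines $\mathsf R_0$ and $\Gamma$. For $3/4<s'<s$, elliptic regularity, duality and interpolation give a uniform bound $H^{-1/2}_{s'}\to H^{3/2}_{-s'}$. Compact embeddings on both sides turn weak convergence into the stated norm convergence.

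*The last assertion.* If $\langle f,\Gamma f\rangle=0$, the Fourier transform of $\iota f$ vanishes on the sphere $|\xi|^2=8Z$. Agmon's division theorem [2, Theorem 3.2] states that a function in $H^\sigma$, $\sigma>1/2$, with zero trace on this sphere has its quotient by $|\xi|^2-8Z$ in $H^{\sigma-1}$. So $R_+\iota f=R_-\iota f\in L^2_{2s-2}$. Hence $\mathsf R(z)f\in L^2_{s-3/2}$, and the equation $\mathsf H_0\mathsf R(z)f=f$ controls the gradient. ∎

### 4.2. The full operator

For small $\lambda\le0$, put $\mathsf m=(2+\lambda+A^0)^{1/2}$ and $\mathsf d=\boldsymbol\sigma\cdot(-i\nabla-A)$, where $\boldsymbol\sigma$ denotes the Pauli matrices. For $(U_1,U_2,U_3)$ with values in $\mathbb C^2\oplus\mathbb C^2\oplus\mathbb C^4$, define
$$J_\lambda(U_1,U_2,U_3)=(u,w),\qquad u=\binom{\mathsf m^{-1}U_1-\mathsf m^{-2}\mathsf d\,\mathsf mU_2}{\mathsf mU_2},\qquad w=U_3.$$
Both $J_\lambda$ and its formal adjoint are invertible on distributions. Multiplying out gives the Schur factorization
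$$J_\lambda^*T_0J_\lambda=\mathbf D_\lambda+\mathcal W_\lambda,$$
$$\mathbf D_\lambda=\operatorname{diag}(-1,\ \mathsf H_\lambda,\ 1+2\omega+\lambda-\bar D),\qquad\mathcal W_\lambda=\operatorname{diag}(0,W_\lambda,-\bar V)+J_\lambda^*\mathcal KJ_\lambda.$$
Here $W_\lambda$ is defined by $\mathsf H_\lambda+W_\lambda=\mathsf m\mathsf d\,\mathsf m^{-2}\mathsf d\,\mathsf m+1-(1+\lambda+A^0)^2$. It is a symmetric short-range operator, whose only singularity is a multiple of $1/r$ in the term of order zero.

Put
$$\mathcal X=L^2\oplus L^2_{7/8}\oplus L^2,\qquad\mathcal Y=L^2\oplus H^1_{-7/8}\oplus H^1.$$
By Lemma 3, $\mathbf D_{\lambda_N(z)}^{-1}$ converges in norm to an operator $\mathbf R(z):\mathcal X\to\mathcal Y$. The operator $\mathcal W_\lambda:\mathcal Y\to\mathcal X$ is bounded, symmetric and continuous in $\lambda$. Moreover, $\mathcal W_0\mathbf R(z)$ is compact on $\mathcal X$. For the term $W_0$, this follows because $H^2_{-7/8}$ embeds compactly in $H^1_{-1}$, and $W_0:H^1_{-1}\to L^2_1$ is bounded.

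The limit problem may have a kernel, which we remove by a modification of finite rank. Fix increasing finite-rank orthogonal projections $\Pi_n$ on $L^2(\mathbb R^3,\mathbb C^8)$, whose ranges lie in $C_c^\infty$ and have union dense in $L^2_1$. For $\Pi=\Pi_n$ and $\varepsilon>0$, put
$$T_*=T_0+\varepsilon\Pi,\qquad\mathcal W_*=\mathcal W_0+\varepsilon J_0^*\Pi J_0,\qquad\tilde F=(F,\Pi):L^2\to\mathcal E\oplus\operatorname{Ran}\Pi.$$

**Lemma 4.** *For every large $n$ there are $\varepsilon>0$ and an interval $I=[z_0,z_1]\subset(0,1)$, with $z_0<z_1$, such that:*

1. *$1+\mathcal W_*\mathbf R(z)$ is invertible on $\mathcal X$ for $z\in I$;*
2. *for large $N$, $T_*$ is invertible on $I_N=\lambda_N(I)$;*
3. *the self-adjoint operators $\tilde K_N(z)=(\tilde FT_*^{-1}\tilde F^*)(\lambda_N(z))$ converge in trace norm, uniformly on $I$.*

*In particular, $K_N(z)=(FT_*^{-1}F^*)(\lambda_N(z))$ converges to*
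$$K(z)=F(0)J_0\,\mathbf R(z)\big(1+\mathcal W_*\mathbf R(z)\big)^{-1}J_0^*F(0)^*.$$

*Proof.* Write $\mathbf R=\mathbf R(1/2)$. The space $\mathcal N=\ker(1+\mathcal W_0\mathbf R)$ is finite-dimensional, and $J_0\mathbf R$ is injective on it. For large $n$, so is $\Pi J_0\mathbf R$.

Suppose that $1+\mathcal W_*\mathbf R$ has unit null vectors $f_j$ for a sequence $\varepsilon_j\downarrow0$. By compactness, a subsequence converges to a unit vector $f\in\mathcal N$. Pair the equation for $f_j$ with $\mathbf Rf$. By symmetry this gives $\langle\Pi J_0\mathbf Rf,\Pi J_0\mathbf Rf_j\rangle=0$. In the limit $\Pi J_0\mathbf Rf=0$, a contradiction. So item 1 holds at $z=1/2$ for small $\varepsilon$, and by continuity on an interval.

For $\lambda\in I_N$ with $N$ large, and $h\in H^1_1$, the function
$$U=J_\lambda\mathbf D_\lambda^{-1}\big(1+(\mathcal W_\lambda+\varepsilon J_\lambda^*\Pi J_\lambda)\mathbf D_\lambda^{-1}\big)^{-1}J_\lambda^*h$$
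lies in $L^2$ and solves $T_*U=h$. By ellipticity it lies in $H^1$. Thus the self-adjoint Fredholm operator $T_*$ has dense range and is invertible. Item 3 follows from this formula and the Hilbert–Schmidt properties of $F$. ∎

## 5. The coupling at the threshold has infinite rank

**Proposition 5.** *For any choices as in Lemma 4, $K(z_1)-K(z_0)$ has infinite rank.*

*Proof.* Suppose that the rank is finite. Throughout this proof $\lambda=0$.

**Step 1: the amplitude has finite-dimensional range.** For $g\in\mathcal E$ we have $F^*g=\mathsf j^*b_g$, where
$$b_g(x)=\frac{\sqrt{\nu_0}}{4\pi}\int_{S^2}e^{i\nu_0\theta\cdot x}(I-\theta\theta^T)g(\theta)\,d\theta.$$
This field and its gradient are bounded by $C\|g\|$. For any vector field $b$ with $\mathsf j^*b\in H^1_1$, put
$$f(z)=(1+\mathcal W_*\mathbf R(z))^{-1}J_0^*\,\mathsf j^*b,\qquad\mathcal Ab=\Gamma f_2(z_0),$$
where $f_2$ is the second component of $f$. The *amplitude* $\mathcal Ab$ depends linearly and continuously on $\mathsf j^*b$. For $b=b_g$, differentiation gives
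$$\frac d{dz}\langle g,K(z)g\rangle=\frac{\pi}{\sin^2\pi z}\langle f_2(z),\Gamma f_2(z)\rangle\ge0.$$
So $\mathcal Ab_g=0$ for every $g$ in the kernel of $K(z_1)-K(z_0)$. Hence $\mathcal V=\{\mathcal Ab_g:g\in\mathcal E\}$ is finite-dimensional.

Choose an orthonormal basis $\theta,\theta',\mathbf e$ of $\mathbb R^3$ with $\Phi(\theta)\ne0$. Consider the fields $b=\mathbf e\,e^{\mathbf p\cdot x}$ with $\mathbf p=i\nu_0(\theta\cos\vartheta+\theta'\sin\vartheta)$. For real $\vartheta$ these are bounded, locally uniform limits of fields $b_g$, together with their gradients. So $\mathcal Ab\in\mathcal V$. By analytic continuation, this remains true throughout the strip of complex $\vartheta$ where $|\operatorname{Re}\mathbf p|<\kappa$.

**Step 2: a rapidly decaying solution.** For small $\delta>0$, define $\tau$ and $\mu$ by
$$\tau+\mu=\kappa-\delta,\qquad\tau^2-\mu^2=\nu_0^2.$$
As $\delta\to0$, $\mu$ tends to $(\kappa^2-\nu_0^2)/(2\kappa)$, which lies in $(0,\kappa/2)$ because $\omega<0$. For either sign, put
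$$\mathbf p=\mu\theta\mp i\tau\theta',\qquad\mathbf q=\tau(\theta\pm i\theta').$$
Then $\mathbf p\cdot\mathbf p=-\nu_0^2$, $\mathbf q\cdot\mathbf q=0$ and $\mathbf p+\mathbf q=(\kappa-\delta)\theta$. All constants below are independent of $\delta$.

The vectors $\mathcal A(\mathbf e\,e^{\mathbf p\cdot x})$ are bounded in $\mathcal V$. So we can choose $g$ with $\|g\|\le C$ such that $b=\mathbf e\,e^{\mathbf p\cdot x}-b_g$ satisfies $\mathcal Ab=0$. For this $b$, let
$$f=f(z_0),\qquad\hat U=\mathbf R(z_0)f,\qquad U=(u,w)=J_0\hat U.$$
Then $\|U\|_{L^2_{-1}}\le C$ and $T_*(0)U=\mathsf j^*b$. By (5), the first row of this equation is
$$(H+1)u=-e^{\mathbf p\cdot x}(\alpha\cdot\mathbf e)\phi+h,\qquad\|e^{\kappa'\langle x\rangle}h\|_{H^1}\le C_{\kappa'}\quad(\kappa'<\kappa).\tag{7}$$
In particular, $u$ is bounded in $H^2_{\rm loc}$.

Since $f=J_0^*\,\mathsf j^*b-\mathcal W_*\hat U$, both $\hat U_1=-f_1$ and $f_2+W_0\hat U_2$ belong to every $L^2_s$. We have $\Gamma f_2=0$. So if $f_2\in L^2_s$ with $s>3/4$, Lemma 3 gives $\hat U_2\in H^1_{s-3/2}$, and then $f_2\in L^2_{s+1/2}$. By iteration and (7), $u\in H^2_s$ for every $s$.

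**Step 3: exponential bounds.** Apply Lemma 1 to a cutoff of $u$, with $P=M_{-1}(H+1)$ and $\varphi=aR\log(1+r/R)$. Here $k=0$ and $\zeta=2Z$. The hypotheses hold uniformly for $R\ge1$ and $a\in[\kappa/4,\kappa]$. Letting $R\to\infty$, we obtain for a fixed $r_1$
$$\int_{r>r_1}re^{2ar}|u|^2\le C+C\int_{r>1}r^2e^{2ar}|Pu|^2.$$
For large $\varrho$, take $a=\kappa-\mu-1/\varrho$. By (7) and Lemma 2, the right side is at most
$$C+C\int_{r>1}r^{2+2\gamma}e^{-2r/\varrho}e^{2\mu(\theta\cdot x-r)}\,dx\le C\varrho^{2\gamma+4},$$
because the angular integral of the last factor is $O(1/r)$. Since $\kappa-\mu=\tau+\delta$, it follows that
$$\|e^{(\tau+\delta)r}u\|_{L^2(\varrho<r<2\varrho)}\le C\varrho^{\gamma+3/2}.$$
On the same shell, $e^{\tau(\theta\cdot x-r)}$ has $L^2$ norm $O(\varrho)$. By Cauchy–Schwarz,
$$\int_{\varrho<r<2\varrho}|e^{\mathbf q\cdot x}u|\le C\varrho^{\gamma+5/2}e^{-\delta\varrho}.$$
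Sum over dyadic $\varrho$ and use $V=O(1/r)$. We get $e^{\mathbf q\cdot x}u\in L^1$ and
$$\int|e^{\mathbf q\cdot x}|\,(|Vu|+|h|)\,dx\le C\delta^{-\gamma-3/2}.\tag{8}$$

**Step 4: the contradiction.** Integration by parts gives
$$\int e^{\mathbf q\cdot x}(D+1)u=(i\alpha\cdot\mathbf q+\beta+1)\int e^{\mathbf q\cdot x}u.$$
The matrix $i\alpha\cdot\mathbf q+\beta-1$ annihilates the right side, because $\mathbf q\cdot\mathbf q=0$. Put $\ell_\delta=\int e^{(\kappa-\delta)\theta\cdot x}\phi\,dx$. Then (7) and (8) give
$$(i\alpha\cdot\mathbf q+\beta-1)(\alpha\cdot\mathbf e)\,\ell_\delta=O(\delta^{-\gamma-3/2}).$$
Subtract these relations for the two signs in $\mathbf q$. Since $\alpha\cdot\theta'$ and $\alpha\cdot\mathbf e$ are unitary, we get $\ell_\delta=O(\delta^{-\gamma-3/2})$.

On the other hand, the angular integral defining $\ell_\delta$ concentrates at $\theta$ for large $r$. By Lemma 2,
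$$\ell_\delta=\Big(\frac{2\pi}\kappa\Phi(\theta)+o(1)\Big)\int_0^\infty r^{\gamma+1}e^{-\delta r}\,dr.$$
Thus $|\ell_\delta|\asymp\delta^{-\gamma-2}$, a contradiction. ∎

## 6. Without unstable roots the rank is finite

**Proposition 6.** *Suppose $T_+$ is invertible throughout some half-disc $\mathbb D_\rho^+$. Then, for $\Pi=\Pi_n$ with $n$ large, $K(z_1)-K(z_0)$ has finite rank.*

Together with Proposition 5 and §3, this proves part (a) of the Theorem.

*Proof.* Write $\lambda=\xi+iy$ and $d=\operatorname{rank}\Pi$. The operator $T_-=T_+^\#$ is invertible in the lower half-disc. By the analytic Fredholm theorem, $T_-^{-1}$ is meromorphic on the slit disc. Define the scattering matrix
$$S=1+2iFT_-^{-1}F^\#.$$
The operator $S-1$ is trace class. Where both $T_\pm$ are invertible, $S^{-1}=1-2iFT_+^{-1}F^\#$. Hence $S$ is unitary on $(-\rho,0)$, and its singularities on this interval are removable. There we write $\det S=e^{i\Theta}$.

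We will bound the increase of $\Theta$ over one period of the variable $z$, uniformly in $N$, and then use this to bound the rank.

**Step 1: a dissipativity estimate.** For $\lambda\in\mathbb D_\rho^+$ and $U=(u,w)\in H^1$,
$$-\operatorname{Im}\langle U,T_-U\rangle=\|FU\|^2+y\big(\|U\|^2-2\|w\|^2+\langle U,\mathcal C_1U\rangle\big),$$
where $\mathcal C_1(\lambda)$ is built from difference quotients of $\mathcal K$ and $F$. Inverting $1+2\omega+\lambda-\bar D$ in the second row of $T_-U$ gives
$$\|w\|\le C\|T_-U\|+\|\mathcal C_2U\|.$$
Both $\mathcal C_1(\lambda)$ and $\mathcal C_2(\lambda)$ are compact, and are norm-continuous on the closed half-disc. For large $n$, the norms $\|\mathcal C_j(1-\Pi)\|$ are therefore uniformly small. We obtain
$$\tfrac y2\|U\|^2+\|FU\|^2\le-\operatorname{Im}\langle U,T_-U\rangle+Cy\big(\|\Pi U\|^2+\|T_-U\|^2\big).$$
For $0<\eta\le1$, put $L_\eta=T_--i\eta\Pi$ and $f=L_\eta U$. Then
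$$\tfrac y2\|U\|^2+\|FU\|^2+(\eta-C_0y)\|\Pi U\|^2\le-\operatorname{Im}\langle U,f\rangle+C_0y\|f\|^2.\tag{9}$$
Shrink $\rho$ so that $C_0\rho\le1/2$. By (9), $L_\eta$ is invertible for $0<y\le\eta/C_0$, and $L_1$ is invertible on all of $\mathbb D_\rho^+$. Taking $f\in\operatorname{Ran}\Pi$ shows that $\Pi L_1^{-1}\Pi$ and $FL_1^{-1}\Pi$ are bounded on $\mathbb D_\rho^+$.

Put $S_\eta=1+2iFL_\eta^{-1}F^\#$ and take $f=F^\#g$ in (9). We have
$$\tfrac14(\|S_\eta g\|^2-\|g\|^2)=\|FU\|^2+\operatorname{Im}\langle FU,g\rangle,$$
$$|\langle U,f\rangle-\langle FU,g\rangle|\le\tfrac y2\|U\|^2+\tfrac1{2y}\|(F(\lambda)-F(\bar\lambda))^*g\|^2.$$
Since $F$ is holomorphic in Hilbert–Schmidt norm, it follows that
$$\tfrac14(\|S_\eta g\|^2-\|g\|^2)+(\eta-C_0y)\|\Pi U\|^2\le y\langle g,\mathcal Tg\rangle,\tag{10}$$
where $\mathcal T(\lambda)\ge0$ and $\operatorname{tr}\mathcal T\le C$. In particular, $S_1$ and $\Pi L_1^{-1}F^\#$ are bounded on $\mathbb D_\rho^+$.

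**Step 2: counting the roots of $L_\eta$.** On $\operatorname{Ran}\Pi$, define the $d\times d$ matrices
$$G=1+i\Pi L_1^{-1}\Pi,\qquad G_\eta=\eta+(1-\eta)G.$$
The operator $T_-$ is invertible exactly when $G$ is, and $L_\eta$ exactly when $G_\eta$ is.

For $t\geq0$, the matrix $G_\eta+t$ is a positive multiple of some $G_{\eta'}$ with $\eta\le\eta'\le1$. So for $0<y\le\eta/C_0$, the eigenvalues of $G_\eta$ avoid $(-\infty,0]$. Summing their principal arguments gives a continuous branch with
$$|\arg\det G_\eta|\le\pi d\qquad\text{for }0<y\le\eta/C_0.\tag{11}$$

The matrix $G$ is bounded and holomorphic, and $\det G\not\equiv0$. By the theorems of Fatou and Riesz, $G$ has invertible nontangential limits almost everywhere on the diameter. After decreasing $\rho$, we may therefore assume that $G$ is continuous and invertible along the closed arc $\{|\lambda|=\rho,\ y\ge0\}$. On this arc, $G_\eta\to G$ uniformly as $\eta\to0$.

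Apply the argument principle on $\mathbb D_\rho^+\cap\{y>\eta/C_0\}$, using (11) on the bottom edge. It shows that the number of zeros of $\det G_\eta$ in $\mathbb D_\rho^+$ stays bounded as $\eta\to0$.

From now on, let $\eta\to0$ along a sequence for which these zeros converge. Choose $\rho'<\rho/2$ so that $\overline{\mathbb D}_{\rho'}$ contains none of the limits, except possibly $0$. By Hurwitz's theorem, $T_-$ is invertible on $\mathbb D_{\rho'}^+$.

**Step 3: $S$ is almost a contraction.** Let $\mathcal M(S)=\sup_{k\ge0}\|\wedge^kS\|$. This is the product of the singular values of $S$ that exceed $1$, and $|\det S|\le\mathcal M(S)$. We claim that
$$\mathcal M(S(\lambda))\le e^{C_1y},\qquad\lambda\in\mathbb D_{\rho'}^+.\tag{12}$$

By (10), for $y\le\eta/C_0$ we have $S_\eta^*S_\eta\le1+4y\mathcal T$, and hence $\mathcal M(S_\eta)\le e^{Cy}$. Also,
$$S_\eta-S_1=2(1-\eta)\,FL_1^{-1}\Pi\;G_\eta^{-1}\;\Pi L_1^{-1}F^\#$$
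has rank at most $d$ and norm at most $C/|\det G_\eta|$. Interlacing of singular values gives $\mathcal M(S_\eta)\le C|\det G_\eta|^{-d}$ on $\mathbb D_\rho^+$.

Let $B_\eta(\lambda)=\prod_j(\lambda-\zeta_j)/(\lambda-\bar\zeta_j)$, where $\zeta_j$ are the zeros of $\det G_\eta$ in $\mathbb D^+_\rho$, with multiplicity. Then $B_\eta^d\,(\wedge^kS_\eta)$ is holomorphic on $\mathbb D_\rho^+$. Its norm has upper limit at most $1$ on the diameter. On the arc it is bounded independently of $k$ and $\eta$.

The harmonic measure of the arc is $O(y)$ in $\mathbb D^+_{\rho/2}$. The maximum principle, applied to the logarithm of the norm, therefore gives $|B_\eta|^d\mathcal M(S_\eta)\le e^{Cy}$ there.

Let $\eta\to0$. The factors of $B_\eta$ with $\zeta_j\to0$ tend to $1$. The other factors have limits of modulus at least $e^{-Cy}$ on $\mathbb D_{\rho'}^+$. This proves (12).

**Step 4: the phase over $I_N$.** We show that, for large $N$,
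$$\int_{I_N}\Theta'\,d\xi\le C.\tag{13}$$
On $I_N$, put
$$\Delta_N=\det(L_1T_*^{-1})=\det(1-\Xi\tilde K_N),\qquad\Xi=\operatorname{diag}(i,\ i+\varepsilon).$$
The operator $\Xi^{-1}$ has negative definite imaginary part, while $\tilde K_N$ and its limit are self-adjoint. So $\Delta_N$ does not vanish, and as a function of $z\in I$ it converges uniformly to a continuous nonvanishing function. The increment of its argument is therefore bounded in $N$. Also $L_1$ is invertible on $I_N$, so $G$ is holomorphic near $I_N$.

On $I_N$ we have $\det(T_-T_*^{-1})=\Delta_N\det G$, and $\det(T_+T_*^{-1})$ is its complex conjugate. Since $\det S=\det(T_+T_-^{-1})$, away from the zeros of $\det G$ we get
$$\Theta'=-2\operatorname{Im}\frac{\Delta_N'}{\Delta_N}-2\operatorname{Im}\frac{(\det G)'}{\det G}.$$

Take $a<b$ in $I_N$ that are not zeros of $\det G$, and follow the upper semicircle from $a$ to $b$. For small $\eta$, $\det G_\eta$ has no zeros on this semicircle or in the open half-disc beneath it. So the branch in (11) extends to that region, and the increment of $\arg\det G_\eta$ along the semicircle is at least $-2\pi d$. Letting $\eta\to0$, the same holds for $\det G$.

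Now deform the semicircle onto the real axis. Each real zero of $\det G$ contributes $-\pi$ times its multiplicity. Hence
$$\int_a^b\operatorname{Im}\frac{(\det G)'}{\det G}\,d\xi\ge-2\pi d.$$
Letting $a$ and $b$ tend to the endpoints of $I_N$ proves (13).

**Step 5: the phase over a full period.** Put
$$\xi_0=\lambda_N(z_0),\qquad\xi_1=\lambda_N(z_1),\qquad\xi_2=\lambda_{N+1}(z_0).$$
By hypothesis $T_+$ is invertible on $\mathbb D_{\rho'}^+$, so $\det S$ has no zeros there. By (12), the function $C_1y-\log|\det S|$ is then harmonic and nonnegative. It vanishes on $(-\rho',0)$, where its normal derivative is $C_1+\Theta'$.

We use the boundary Harnack inequality. If a nonnegative harmonic function in a half-disc vanishes on the diameter, then its normal derivatives at any two points of the middle half of the diameter are comparable, with an absolute constant.

Apply this to the half-disc with centre $\xi_0$ and radius $|\xi_0|/2\asymp N^{-2}$. The intervals $I_N$ and $[\xi_0,\xi_2]$ both have length comparable to $N^{-3}$. So (13) gives
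$$\int_{\xi_0}^{\xi_2}(C_1+\Theta')\,d\xi\le C.$$

On the negative axis write $S'=iQS$. The operator $Q=Q_+-Q_-$ is self-adjoint and trace class, with $\operatorname{tr}Q=\Theta'$. We have $S(\xi+iy)S(\xi)^{-1}=1-yQ+O(y^2)$. Test (12) on exterior products of eigenvectors of $Q$ with negative eigenvalues, and let $y\downarrow0$. This gives $\operatorname{tr}Q_-\le C_1$. Therefore, as $N\to\infty$,
$$\int_{\xi_0}^{\xi_2}\operatorname{tr}Q_+\,d\xi\le C_2,\qquad\int_{\xi_0}^{\xi_2}\operatorname{tr}Q_-\,d\xi=o(1).\tag{14}$$

**Step 6: the rank.** On $I_N$, the resolvent identity shows that $S$ differs by an operator of rank at most $d$ from
$$S_*=1+2iF(T_*-iF^*F)^{-1}F^*=(1+iK_N)(1-iK_N)^{-1}.$$
At poles of $T_-^{-1}$ this holds by continuity. By Lemma 4,
$$S_*(\lambda_N(z))\to S_\infty(z):=(1+iK(z))(1-iK(z))^{-1}.$$

Take a unit vector $g$ with $Sg=S_*g$ at $\xi_0$, $\xi_1$ and $\xi_2$. This imposes at most $3d$ linear conditions. All errors below are uniform in $g$. Put $v(\xi)=S(\xi)g$ and $\chi=Q_+^{1/2}v\in L^2([\xi_0,\xi_2];\mathcal E)$.

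Both $S_*(\xi_0)$ and $S_*(\xi_2)$ tend to $S_\infty(z_0)$, so $v(\xi_2)-v(\xi_0)=o(1)$. By (14),
$$v(\xi)-v(\xi_0)=i\int_{\xi_0}^\xi Q_+^{1/2}\chi+o(1).\tag{15}$$
In particular $\int_{\xi_0}^{\xi_2}Q_+v=o(1)$. It follows that
$$\|\chi\|^2=\int_{\xi_0}^{\xi_2}\langle v-v(\xi_0),Q_+v\rangle\,d\xi+o(1)=\langle\mathsf V\chi,\chi\rangle+o(1),$$
where $\mathsf V$ is the Volterra operator with kernel $iQ_+^{1/2}(\xi)Q_+^{1/2}(\xi')\mathbf 1_{\xi'<\xi}$.

By (14), the Hilbert–Schmidt norm of $\mathsf V$ is at most $C_2$. Hence $\|\mathsf V\chi\|\le\frac12\|\chi\|$ after at most $4C_2^2$ further linear conditions on $g$. For such $g$ we get $\|\chi\|=o(1)$. Then (15) gives $v(\xi_1)-v(\xi_0)=o(1)$.

Thus the fixed operator $S_\infty(z_1)-S_\infty(z_0)$ has arbitrarily small norm on subspaces of codimension at most $3d+4C_2^2$. Its rank is therefore at most that number. Finally,
$$S_\infty(z_1)-S_\infty(z_0)=2i\,(1-iK(z_1))^{-1}\big(K(z_1)-K(z_0)\big)(1-iK(z_0))^{-1},$$
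so $K(z_1)-K(z_0)$ has finite rank. ∎

## 7. Nonlinear instability

We prove part (b). In the rotating frame, the deviation $Y\in\mathcal Z^k$ from the solitary wave satisfies
$$\dot Y=\mathcal LY+\mathcal N(Y).$$
Here $\mathcal N$ is a sum of bounded quadratic and cubic maps on $\mathcal Z^k$. This holds because $H^k$ is an algebra and $(-\Delta)^{-1}(f\bar g)\in W^{k,\infty}$ for $f,g\in H^k$. In particular, solutions are locally unique in both time directions.

The operator $\mathcal L$ is a bounded perturbation of the free Dirac and wave generator, whose spectrum is imaginary. The perturbation is relatively compact, since $\phi$, $V$ and their derivatives vanish at infinity. So $\mathcal L$ generates a group, and its spectrum in the right half-plane consists of eigenvalues with bounded real parts.

By part (a), we can choose an eigenvalue $\Lambda$ with $2\operatorname{Re}\Lambda>\sup\operatorname{Re}\sigma(\mathcal L)>0$. Let $Y_*$ be an eigenvector with $\operatorname{Re}Y_*\ne0$. We seek a solution
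$$Y(t)=\sum_{j+l\ge1}Y_{jl}\,e^{(j\Lambda+l\bar\Lambda)t},\qquad t\le0,\qquad Y_{10}=\epsilon Y_*,\qquad Y_{lj}=\overline{Y_{jl}}.$$
The equations for the remaining coefficients are
$$Y_{jl}=(j\Lambda+l\bar\Lambda-\mathcal L)^{-1}\mathcal N(Y)_{jl},\qquad j+l\ge2.$$
These resolvents exist by the choice of $\Lambda$. They are uniformly bounded, by the Hille–Yosida estimate for large $j+l$.

For small $\epsilon>0$, the contraction principle in the norm $\sum\|Y_{jl}\|$ solves these equations, with $\sum_{j+l\ge2}\|Y_{jl}\|=O(\epsilon^2)$. We obtain a real solution on $(-\infty,0]$ such that $Y(t)\to0$ in $\mathcal Z^k$ as $t\to-\infty$, and
$$Y(0)=2\epsilon\operatorname{Re}Y_*+O(\epsilon^2)\ne0.$$

Every point of the orbit is an equilibrium in the rotating frame. Our solution is not constant, so by uniqueness its value at $t=0$ is not on the orbit. The orbit is closed in $L^2$, because rotations and phases form a compact group and translations to infinity converge weakly to zero. Hence this value has $L^2$-distance $\epsilon_0>0$ from the orbit. Taking the values at times $-T$, with $T\to\infty$, as initial data proves part (b). ∎
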